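\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\def\R{{\mathbb R}}
\def\Prob{{\mathbb P}}
\def\Exp{{\mathbb E}}
\def\Vol{{\rm Vol}}
\def\eps{\varepsilon}

\title{Superconcentration of distances, and equilateral sets of size $(n/\log n)^{1/4}$ in every normed space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be an arbitrary real normed space of dimension $n\geq 2$.
We show that $X$ contains at least $c(n/\log n)^{1/4}$ points with all mutual distances exactly equal to one.
Petty's conjecture predicts $n+1$ such points, while the general bound of Swanepoel and Villa is $\exp(c\sqrt{\log n})$.
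More generally, if $n\geq Cm^4\log m$ then every $m$-point metric space with distances in $[1,1+cm^{-3}]$
embeds into $X$ isometrically.
The points are obtained by correcting a random configuration, drawn from a model
in which all distance constraints are balanced against each other.
The correction rests on a theorem about arbitrary convex sets: after a very small shift of a typical point,
one can step from it in both directions along a large family of vectors without leaving the set.
\end{abstract}

\section{Introduction}

A subset of a normed space $X$ is {\it equilateral} if all distances between its distinct points are the same.
The largest cardinality of such a set is denoted by $e(X)$.
A conjecture of C.M.~Petty \cite{Petty} states that $e(X)\geq n+1$ for every $n$-dimensional space,
so that no norm is worse than the Euclidean one.
This note deals with the growth of $e(X)$ as $n\to\infty$, under no assumptions on the norm.
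Its probabilistic part is an estimate for the set of two-sided steps available at a random point of a convex set.
Its geometric part turns that estimate into the bound $e(X)\geq n^{1/4-o(1)}$.

The conjecture is known for $n\leq 3$ \cite{Petty}, for $n=4$ (V.V.~Makeev \cite{Makeev}) and,
by a recent preprint of K.~Yang \cite{Yang}, for $n=5$.
It also holds for several classes of norms; see \cite{Kobos,Frankl} and the survey \cite[Section~3]{Swanepoel}.
P.~Brass \cite{Brass} and B.V.~Dekster \cite{Dekster} proved it for spaces very close to $\ell_2^n$
by a fixed point argument, and deduced from Dvoretzky's theorem that $e(X)$ tends to infinity with the dimension.
K.J.~Swanepoel and R.~Villa treated spaces close to $\ell_\infty^n$ and applied
the $\ell_2$--$\ell_\infty$ dichotomy of N.~Alon and V.~Milman \cite{AM}.
To our knowledge, their result is the best general estimate in the literature:

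\begin{theor}[\cite{SV}]\label{th: SV}
Every $n$-dimensional normed space $X$ satisfies $e(X)\geq \exp(c\sqrt{\log n})$, where $c>0$ is a universal constant.
\end{theor}

Passing to a subspace close to $\ell_2^k$ or $\ell_\infty^k$ cannot give more:
for $X=\ell_p^n$ with $p=\sqrt{\log n}$, such subspaces have dimension at most $\exp(C\sqrt{\log n})$.
On the other hand, {\it almost} equilateral sets of exponential size exist in every space,
as shown by J.~Arias-de-Reyna, K.~Ball and R.~Villa \cite{ABV}.
So the difficulty lies in the exact equality of the distances,
and the problem arises whether $e(X)$ is always at least a fixed power of $n$.
We answer it affirmatively, with the exponent $1/4$ up to a logarithmic factor.

\begin{theor}[{\bf Simplices with prescribed edges}]\label{th: main}
There are universal constants $c,C>0$ with the following property.
Let $m\geq 3$, let $X$ be a real normed space of dimension $n\geq Cm^4\log m$,
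and let $d_{ij}\in[1,1+cm^{-3}]$, $1\leq i<j\leq m$, be arbitrary numbers.
Then there are points $p_1,\dots,p_m\in X$ with
$$\|p_i-p_j\|=d_{ij}\quad\mbox{for all }\;i<j.$$
\end{theor}

Translates $P+p_i$ of a convex body $P$ touch pairwise exactly when the points $p_i$ are at mutual distance one
in the norm with the unit ball $P-P$. Hence, taking all $d_{ij}$ equal to one, we get

\begin{cor}\label{c: equilateral}
For every $n\geq 2$ and every $n$-dimensional real normed space $X$,
$$e(X)\geq c\,(n/\log n)^{1/4}.$$
Equivalently, every convex body in $\R^n$ has at least that many pairwise touching translates.
\end{cor}

For comparison, the argument of \cite{SV} produces $cn^{1/3}$ points when $X$ is assumed to be
within the Banach--Mazur distance $3/2$ of $\ell_2^n$.
We do not prove Petty's conjecture, or any bound linear in $n$.

\bigskip

The idea of seeking concentration through balancing comes from K.~Tikhomirov's work \cite{Tikhomirov} on the randomized Dvoretzky theorem.
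There, the random model is first adapted to the norm so that all directions contribute equally
(the balancing conditions of the $\ell$-position).
The gradient of the norm is then split into a flat and a spiky part, and balancing shows that the spiky part is rare.
The outcome is superconcentration in the sense of \cite{Chatterjee}.
We balance the distance constraints in place of the directions, and the tools are different.
For Gaussian vectors the method yields relative fluctuations of order $1/\log n$,
which is optimal for the cube and too large for our purposes.
We therefore take the configuration uniformly from the convex body
\begin{equation}\label{eq: K}
K:=\big\{(x_1,\dots,x_m)\in X^m:\ \|x_i+x_j\|\leq 1,\ \|x_i-x_j\|\leq 1\ \mbox{ for all }i\neq j\big\},
\end{equation}
and use the Brunn--Minkowski inequality instead of Talagrand's $L_1$--$L_2$ bound.
This device is borrowed from B.~Klartag and S.~Moshe \cite{KM}, who used the uniform measure on a ball of operators
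to obtain polynomial dependence on $\eps$ in Dvoretzky's theorem.
All constraints in \eqref{eq: K} carry the same share of the volume,
and as a consequence the distances fluctuate by about $m/n$, whatever the norm.

It remains to remove these small errors.
As in \cite{Brass,Dekster,SV}, this is done by a fixed point argument,
for which one needs to change a single distance while hardly affecting the others.
In the Euclidean space, moving $x_i$ along $x_j$ does the job.
For a general norm such a move is noticed, to the first order, by the functionals which almost norm the other edges.
The next theorem loosely resembles the flat/spiky decomposition:
by restricting the move to a set of not too small volume, one can hide it from all these functionals at once.

\begin{theor}\label{th: steps}
Let $\Omega\subset\R^n$ be a compact set of positive volume, let $S$ be a compact convex set containing $\Omega$,
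and let $W$ be an origin-symmetric convex body. Assume that
$$\Vol(\Omega+W)\leq e^{\Gamma}\,\Vol(\Omega),$$
and let $\Lambda\geq\Gamma$. Then there is a Borel set $\Omega'\subset\Omega$ with $\Vol(\Omega')\geq\frac34\Vol(\Omega)$
such that for every $\xi\in\Omega'$ one can find $z\in\frac{11\Gamma}{\Lambda}W$ satisfying
$$\Vol\big\{v\in W:\ \xi+z+v/2\in S\ \mbox{ and }\ \xi+z-v/2\in S\big\}\geq e^{-21\Lambda}\,\Vol(W).$$
\end{theor}

The set in the last formula is, up to a translation and a dilation, a part of a Macbeath region of $S$ \cite{Macbeath}.
The statement is trivial if one allows a shift $z$ comparable to the steps.
Its point is that $z$ can be much shorter, and that no smoothness of $S$ is assumed.
The analogous quantity for one-sided steps is the local conductance of the ball walk \cite{KLS}.

\section{Notation and preliminaries}

We identify $X$ with $(\R^n,\|\cdot\|)$ and write $B$ for its unit ball.
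The standard inner product is $\langle\cdot,\cdot\rangle$, and $\Vol$ is the Lebesgue measure in the space
containing the set in question. For an origin-symmetric convex body $W$, its Minkowski functional is $\|\cdot\|_W$.
An inequality containing one or several signs $\pm$ is required to hold for all choices of these signs, made independently.

Throughout, $m\geq 3$ and $N:=mn$. A {\it configuration} is an element $x=(x_1,\dots,x_m)$ of $X^m=\R^N$.
For $L\subset X^m$, the {\it $j$-th slice} of $L$ through $x$ is
$$L_j(x):=\big\{w\in X:\ (x_1,\dots,x_{j-1},w,x_{j+1},\dots,x_m)\in L\big\}.$$
It does not depend on $x_j$.
We call a set of configurations {\it invariant} if it is preserved by all permutations of the points
and by all sign changes $x_j\mapsto -x_j$.
The body $K$ from \eqref{eq: K} is invariant, and $\|x_j\|\leq 1$ for all $x\in K$ and $j\leq m$.

\subsection{Volume and entropy inequalities}

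\begin{theor}[{Brunn--Minkowski; see \cite[Chapter~1]{AGM}}]\label{th: BM}
For non-empty compact sets $A_1,\dots,A_k\subset\R^d$ and positive numbers $\alpha_1,\dots,\alpha_k$ with sum one,
$$\Vol\Big(\sum\nolimits_{l\leq k}\alpha_lA_l\Big)\geq\prod\nolimits_{l\leq k}\Vol(A_l)^{\alpha_l}.$$
\end{theor}

In particular, the logarithm of the volume of parallel sections of a compact convex set is a concave function.
If the set is origin-symmetric, the central section is the largest one.

We write $h(\cdot)$ and $h(\cdot\,|\,\cdot)$ for differential entropy and conditional differential entropy.
We use the chain rule, the invariance of $h$ under volume-preserving linear maps,
and the fact that conditioning does not increase entropy (see \cite{CT}).
We also need the Gibbs inequality: if $V$ takes values in a compact set $W$ and $f$ is a bounded Borel function, then
\begin{equation}\label{eq: gibbs}
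h(V)+\Exp f(V)\leq\log\int_W e^{f(v)}\,dv,
\end{equation}
with equality when the density of $V$ is proportional to $e^f$ on $W$.
For $f=0$ this reads $h(V)\leq\log\Vol(W)$.

\subsection{A fixed point theorem}

The following form of Brouwer's theorem will be convenient.

\begin{theor}[{Poincar\'e--Miranda; see \cite{Kulpa}}]\label{th: PM}
Let $f:[-1,1]^M\to\R^M$ be continuous. Assume that for each $l\leq M$ we have
$f_l(t)\leq 0$ whenever $t_l=1$, and $f_l(t)\geq 0$ whenever $t_l=-1$.
Then $f(t)=0$ for some $t$.
\end{theor}

\section{Basic properties of the balanced model}

Both statements of this section are proved by averaging congruent convex sets, as in \cite[Section~2]{KM}.
The first one says that a single point accounts for no more than its share of the volume of $K$.

\begin{lemma}\label{l: balance}
For $i\leq m$ and $s\geq 0$, let $K^{i,s}$ be the set defined as in \eqref{eq: K},
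but with the bound $1+s$ in place of $1$ in all constraints involving $x_i$. Then
$$\Vol(K^{i,s})\leq e^{2sn}\,\Vol(K).$$
\end{lemma}
\begin{proof}
The sets $K^{1,s},\dots,K^{m,s}$ have equal volumes, and each constraint is relaxed in exactly two of them.
Hence $\frac1m\sum_i K^{i,s}\subset(1+2s/m)K$, and Theorem~\ref{th: BM} gives
$\Vol(K^{i,s})\leq(1+2s/m)^N\Vol(K)$.
\end{proof}

The same averaging, applied to the $m(m-1)$ sets on which one constraint is tightened, shows that
for $x$ uniform in $K$ we have
$$\Prob\big\{\|x_i-x_j\|\leq 1-s\big\}\leq e^{-sn/m},\qquad 0<s<1.$$
We need a version of this superconcentration estimate for subsets of $K$ which may be exponentially small.
Invariance and convexity make up for the loss of volume.

\begin{lemma}\label{l: tight}
Let $\eps\in(0,1/4]$ satisfy $\eps n\geq 8m\log m$.
Let $D\subset(1+\eps)K$ be an invariant compact convex set with $\Vol(D)\geq e^{-\eps N/2}\Vol(K)$.
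Then there is $x\in D$ such that
$$1-2\eps\leq\|x_i-x_j\|\leq 1\quad\mbox{for all }\;i\neq j.$$
\end{lemma}
\begin{proof}
The function $F(s):=\log\Vol(D\cap sK)$ is finite and concave on $(0,\infty)$.
We have $F(1+\eps)\geq\log\Vol(K)-\eps N/2$ and $F(1-\eps)\leq\log\Vol(K)-\eps N$.
So the average slope of $F$ on $[1-\eps,1+\eps]$ is at least $N/4$, and by concavity
\begin{equation}\label{eq: slope}
F(1-\eps-s)\leq F(1-\eps)-sN/4,\qquad 0<s<1-\eps.
\end{equation}
Put $D_0:=D\cap(1-\eps)K$ and consider the $m(m-1)$ non-empty convex sets
$$D_{ij}^\sigma:=\big\{x\in D_0:\ \|x_i+\sigma x_j\|\leq 1-2\eps\big\},\qquad i<j,\ \ \sigma\in\{-1,1\}.$$
By invariance, they have equal volumes. Their Minkowski average is contained in
$D\cap\big(1-\eps-\frac{\eps}{m(m-1)}\big)K$. Theorem~\ref{th: BM} and \eqref{eq: slope} now imply
$$\Vol(D_{ij}^\sigma)\leq e^{-\eps n/(4m)}\,\Vol(D_0)\leq m^{-2}\,\Vol(D_0).$$
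Thus these sets do not cover $D_0$, and any uncovered configuration has the required property.
\end{proof}

\section{Two-sided steps in a convex set}

In this section we prove Theorem~\ref{th: steps}; the sets $\Omega,S,W$ and the numbers $\Gamma\leq\Lambda$ are as in its statement.
A random step that is forced to stay in $\Omega$ tends to drift away from the boundary.
The next lemma constructs a step of large entropy whose drift against a prescribed vector field $b$ is small.
We move along a vector tilted by $b$, and then return along a conditionally independent copy of that vector.
Such copies are a standard tool for entropy inequalities; see, for example, \cite{Tao}.

\begin{lemma}\label{l: resample}
Let $b:\Omega\to\R^n$ be a Borel map with $|\langle b(\xi),v\rangle|\leq\Lambda$ for all $\xi\in\Omega$ and $v\in W$.
Then there are a random vector $\xi$, uniform in $\Omega$, and random vectors $V,V'$ with values in $W$, such that
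$\xi+V-V'\in\Omega$ almost surely,
\begin{equation}\label{eq: drift}
\Exp\langle b(\xi),V'-V\rangle\leq\Gamma,
\end{equation}
and the midpoint $\bar\xi:=\xi+(V-V')/2$ satisfies
\begin{equation}\label{eq: entropy}
h(V,V'\,|\,\bar\xi)\geq 2\log\Vol(W)-4\Lambda.
\end{equation}
\end{lemma}
\begin{proof}
Take $\xi$ uniform in $\Omega$. Given $\xi$, let $V$ have the density
$$Z(\xi)^{-1}e^{\langle b(\xi),v\rangle}\ \ \mbox{on }W,\qquad Z(\xi):=\int_We^{\langle b(\xi),v\rangle}\,dv.$$
Since $W$ is symmetric, $Z(\xi)\geq\Vol(W)$. So the density is at most $e^\Lambda/\Vol(W)$, and
\begin{equation}\label{eq: hV}
h(V\,|\,\xi)\geq\log\Vol(W)-\Lambda.
\end{equation}
Set $Y:=\xi+V$. Given $(\xi,V)$, sample $V'$ from the conditional law of $V$ given $Y$.
Then $(Y,V')$ has the same distribution as $(Y,V)$, so $V'\in W$ and $\xi+V-V'=Y-V'\in\Omega$ almost surely.

Both $Y$ and $\bar\xi$ take values in $\Omega+W$, whence
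\begin{equation}\label{eq: hY}
h(Y)\leq h(\xi)+\Gamma,\qquad h(\bar\xi)\leq h(\xi)+\Gamma.
\end{equation}
The map $(\xi,V)\mapsto(Y,V)$ preserves volume. Therefore
\begin{equation}\label{eq: hV'}
h(V'\,|\,\xi,V)=h(V\,|\,Y)=h(\xi)+h(V\,|\,\xi)-h(Y)\geq h(V\,|\,\xi)-\Gamma.
\end{equation}
Now apply \eqref{eq: gibbs} conditionally on $\xi$, to $V'$ and to $V$; in the second case it is an equality. We get
$$h(V'\,|\,\xi)+\Exp\langle b(\xi),V'\rangle\leq\Exp\log Z(\xi)=h(V\,|\,\xi)+\Exp\langle b(\xi),V\rangle.$$
As $h(V'\,|\,\xi)\geq h(V'\,|\,\xi,V)$, this and \eqref{eq: hV'} give \eqref{eq: drift}.

Finally, the map $(\xi,V,V')\mapsto(\bar\xi,V,V')$ also preserves volume. By \eqref{eq: hY} and \eqref{eq: hV'},
$$h(V,V'\,|\,\bar\xi)=h(\xi)+h(V\,|\,\xi)+h(V'\,|\,\xi,V)-h(\bar\xi)\geq 2h(V\,|\,\xi)-2\Gamma.$$
Together with \eqref{eq: hV} and $\Gamma\leq\Lambda$, this proves \eqref{eq: entropy}.
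\end{proof}

\begin{proof}[Proof of Theorem~\ref{th: steps}]
Note that $\Gamma>0$. For $w\in\R^n$ let
$$\mathcal A(w):=\big\{(v,v')\in W\times W:\ w\pm(v-v')/2\in S\big\},\qquad
\psi(w):=\log\frac{\Vol(\mathcal A(w))}{\Vol(W)^2}.$$
The sets $\mathcal A(w)$ are parallel sections of a convex set, so $\psi:\R^n\to[-\infty,0]$ is concave.
It is finite in the interior of $S$. Put $\theta:=2\Lambda^2/\Gamma$ and
$$\widetilde\psi(w):=\sup_{z\in\R^n}\big(\psi(w+z)-\theta\|z\|_W\big).$$
This function is finite, concave and $\theta$-Lipschitz with respect to $\|\cdot\|_W$, and $\psi\leq\widetilde\psi\leq 0$.
Define $b:=-(\Lambda/\theta)\nabla\widetilde\psi$ at the points of differentiability, and $b:=0$ on the remaining null set.
Then Lemma~\ref{l: resample} applies to $b$; let $\xi,V,V',\bar\xi$ be the resulting random vectors.

The points $\bar\xi\pm(V-V')/2$ are $\xi+V-V'$ and $\xi$, and both belong to $S$.
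Thus $(V,V')\in\mathcal A(\bar\xi)$, and \eqref{eq: gibbs} with \eqref{eq: entropy} yields
$$\Exp\,\psi(\bar\xi)\geq h(V,V'\,|\,\bar\xi)-2\log\Vol(W)\geq-4\Lambda.$$
On the other hand, by concavity we have almost surely
$$\psi(\bar\xi)\leq\widetilde\psi(\bar\xi)\leq\widetilde\psi(\xi)+\big\langle\nabla\widetilde\psi(\xi),\tfrac12(V-V')\big\rangle
=\widetilde\psi(\xi)+\frac{\theta}{2\Lambda}\langle b(\xi),V'-V\rangle.$$
Taking expectations and using \eqref{eq: drift}, we obtain
$$\Exp\,\widetilde\psi(\xi)\geq-4\Lambda-\frac{\theta\Gamma}{2\Lambda}=-5\Lambda.$$
By Markov's inequality, the set $\Omega':=\{w\in\Omega:\widetilde\psi(w)\geq-20\Lambda\}$
has volume at least $\frac34\Vol(\Omega)$.

Let $w\in\Omega'$. There is $z$ with $\psi(w+z)-\theta\|z\|_W\geq-21\Lambda$. Since $\psi\leq0$, it follows that
$$\psi(w+z)\geq-21\Lambda\quad\mbox{and}\quad\|z\|_W\leq 21\Lambda/\theta\leq 11\Gamma/\Lambda.$$
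The convex set $\mathcal A(w+z)$ is origin-symmetric, so its section $\{v'=0\}$ is the largest among the sections with fixed $v'\in W$.
The volume of that section is therefore at least $\Vol(\mathcal A(w+z))/\Vol(W)\geq e^{-21\Lambda}\Vol(W)$, as required.
\end{proof}

\begin{rem}
The shift $z$ cannot be dropped. If $\Omega=S$ is the unit Euclidean ball,
then at most of its points every two-sided step has length $O(n^{-1/2})$.
\end{rem}

\section{The flat directions}

From now on, we fix the parameters
\begin{equation}\label{eq: parameters}
\lambda:=10^{-11}m^{-3},\qquad \eps:=\frac{\lambda}{40},\qquad \delta:=m\lambda,\qquad
\gamma:=\frac1{160},\qquad T:=\frac{n}{1000\,m},
\end{equation}
and assume that
\begin{equation}\label{eq: dimension}
\eps n\geq 8m\log m,
\end{equation}
which is a condition of the form $n\geq Cm^4\log m$. We record the relations
\begin{equation}\label{eq: relations}
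2\lambda\gamma=\eps/2,\qquad 6m\lambda\delta\leq\eps/2,\qquad \lambda+\eps\leq\delta,\qquad \eps\leq\gamma/4,\qquad
\eps N=\delta n/40.
\end{equation}
Given a configuration $x$ and an ordered pair $(i,j)$ of distinct indices,
let $A_{ij}(x)$ be the set of all $v\in X$ such that
\begin{align}
\|v\pm x_k\|&\leq 1+\eps\qquad\mbox{for all }k\neq i,j,\label{eq: A1}\\
\|v\pm x_i\|&\leq 1+\gamma,\label{eq: A2}\\
\|x_i\pm x_k\pm\delta v\|&\leq 1+2\eps\qquad\mbox{for all }k\neq i,j.\label{eq: A3}
\end{align}
This is a compact convex set which does not depend on $x_j$, and \eqref{eq: A2} implies $\|v\|\leq1+\gamma$.
The first two conditions say that $v$ could almost replace $x_j$.
The third one says that $v$ is a flat direction for the other edges at $x_i$:
a step of size $\delta$ increases their lengths by $O(\eps)$ only, and $\eps$ is of order $\delta/m$.

\begin{lemma}[Flat directions are abundant]\label{l: flat}
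Let $L\subset(1+\eps)K$ be a compact set with $\Vol(L)\geq e^{-\eps N/2}\Vol(K)$, and let $x$ be uniform in $L$.
Then for any $i\neq j$,
$$\Prob\big\{\Vol(A_{ij}(x))\geq e^{-T}\,\Vol(L_j(x))\big\}\geq\frac12.$$
\end{lemma}
\begin{proof}
In Theorem~\ref{th: steps} the set of steps may not depend on the moving point, whereas $L_j(x)$ depends on $x_i$.
To get around this, we reveal a rough approximation of $x_i$.
Given $x$, let $y$ be uniform in $x_i+\frac\gamma4B$, and condition on
$$\omega:=\big(y,\ (x_k)_{k\neq i}\big).$$
The pair $(x,y)$ is uniform in the set $\{x\in L,\ \|y-x_i\|\leq\gamma/4\}$.
So, given $\omega$, the point $x_i$ is uniform in
$$\Omega_\omega:=L_i(x)\cap\big(y+\tfrac\gamma4B\big).$$
Define two convex sets, which depend on $\omega$ only:
\begin{align*}
S_\omega&:=\big\{w\in X:\ \|w\pm x_k\|\leq 1+\eps\ \mbox{ for all }k\neq i,j\big\},\\
W_\omega&:=\big\{v\in S_\omega:\ \|v\pm y\|\leq 1+\gamma/2\big\}.
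\end{align*}
Since $L\subset(1+\eps)K$ and $\eps\leq\gamma/4$, we have $\Omega_\omega\subset S_\omega$ and $L_j(x)\subset W_\omega$.
In particular, $W_\omega$ is almost surely an origin-symmetric convex body.
Further, $W_\omega\subset2B$, and every $v\in W_\omega$ satisfies \eqref{eq: A1} and \eqref{eq: A2}.

Let us estimate the volume of a neighbourhood of $\Omega_\omega$.
If $x_i$ is moved by a vector from $4\delta B$, the configuration stays in $(1+\eps)K^{i,4\delta}$,
and the distance from $x_i$ to $y$ stays at most $\gamma/4+4\delta$.
By Fubini's theorem, Lemma~\ref{l: balance} and \eqref{eq: relations},
\begin{align*}
\Exp\,\frac{\Vol(\Omega_\omega+4\delta B)}{\Vol(\Omega_\omega)}
&\leq\frac{(1+\eps)^N\,\Vol(K^{i,4\delta})}{\Vol(L)}\Big(1+\frac{16\delta}{\gamma}\Big)^n\\
&\leq\exp\big(\tfrac32\eps N+8\delta n+2560\,\delta n\big)\leq\exp(2569\,\delta n).
\end{align*}
Set $\Gamma:=2600\,\delta n$. As $\delta n\geq1$, Markov's inequality shows that with probability at least $3/4$,
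\begin{equation}\label{eq: stable}
\Vol(\Omega_\omega+2\delta W_\omega)\leq\Vol(\Omega_\omega+4\delta B)\leq e^\Gamma\,\Vol(\Omega_\omega).
\end{equation}

Fix such $\omega$, and apply Theorem~\ref{th: steps} to the sets $\Omega_\omega$, $S_\omega$, $2\delta W_\omega$ with
$$\Lambda:=44\,\delta\Gamma/\eps=1760\,m\Gamma.$$
With conditional probability at least $3/4$, there is $z$ with $\|z\|\leq 44\delta\Gamma/\Lambda=\eps$ such that
$$\Vol\big\{v\in W_\omega:\ x_i+z\pm\delta v\in S_\omega\big\}\geq e^{-21\Lambda}\,\Vol(W_\omega)\geq e^{-21\Lambda}\,\Vol(L_j(x)).$$
Every $v$ in this set satisfies \eqref{eq: A3}, so it belongs to $A_{ij}(x)$.
To finish, observe that $21\Lambda\leq10^8m^2\lambda n=T$ and $(3/4)^2>1/2$.
\end{proof}

We would like $x_j$ itself to behave as a flat direction at $x_i$. This is arranged by mixing one into it.
An {\it $(i,j)$-move} replaces the point $x_j$ of a configuration $x$ by
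$$(1-\lambda)x_j+\lambda v\quad\mbox{for some }\;v\in A_{ij}(x),$$
and leaves the other points unchanged.
The next lemma shows that the inequalities obtained along the way survive later moves.

\begin{lemma}\label{l: persist}
Consider a sequence of moves in which every ordered pair of indices is used at most once.
Let $p\neq q$, $\sigma\in\{-1,1\}$, $u\in 2\delta B$ and $\tau\geq1-\lambda$.
If $\|x_p+\sigma x_q+u\|\leq\tau$ before the sequence, then $\|x_p+\sigma x_q+u\|\leq\tau+\eps$ after it.
\end{lemma}
\begin{proof}
Suppose that $\|x_p+\sigma x_q+u\|\leq\tau'$ at some moment, where $\tau'\geq1-\lambda$, and that the next move changes $x_p$
(the case of $x_q$ is the same). The vector under consideration becomes
$$(1-\lambda)(x_p+\sigma x_q+u)+\lambda(v+\sigma x_q)+\lambda u.$$
Unless this is the $(q,p)$-move, \eqref{eq: A1} bounds its norm by
$$(1-\lambda)\tau'+\lambda(1+\eps)+2\lambda\delta\leq\tau'+\lambda(\lambda+\eps+2\delta)\leq\tau'+3\lambda\delta.$$
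For the $(q,p)$-move we use \eqref{eq: A2} instead, which adds at most $\lambda\gamma$.
Fewer than $2m$ moves change $x_p$ or $x_q$, and at most two of them are of the exceptional kind.
The total increase is at most $6m\lambda\delta+2\lambda\gamma\leq\eps$.
\end{proof}

\begin{prop}\label{p: large}
Let $D$ be the set of all $x\in(1+\eps)K$ with the following property:
for every ordered pair $(i,j)$ of distinct indices there is $v_{ij}\in2B$ such that
\begin{align}
\|x_i\pm x_k\pm\delta v_{ij}\|&\leq1+3\eps\qquad\mbox{for all }k\neq i,j,\label{eq: F}\\
\|(1-\lambda)x_i\pm(x_j-\lambda v_{ij})\|&\leq1-\lambda+3\eps.\label{eq: G}
\end{align}
Then $D$ is an invariant compact convex set, and $\Vol(D)\geq e^{-\eps N/2}\,\Vol(K)$.
\end{prop}
\begin{proof}
The conditions define a compact convex set in the variables $\big(x,(v_{ij})\big)$, and $D$ is its projection.
Invariance under permutations is clear. If $x_j$ is replaced by $-x_j$, it suffices to replace $v_{ij}$ by $-v_{ij}$ for all $i$.

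List the $m(m-1)$ ordered pairs in any order. Put $L^0:=K$.
If $(i,j)$ is the $s$-th pair, let $L^s$ be the set of all configurations obtained from elements of $L^{s-1}$ by one $(i,j)$-move.
These sets are compact, and Lemma~\ref{l: persist} with $u=0$, $\tau=1$ shows that they are contained in $(1+\eps)K$.
We claim that
\begin{equation}\label{eq: induction}
\Vol(L^s)\geq\big(\tfrac12e^{-\lambda T}\big)^s\,\Vol(K),\qquad s\leq m(m-1).
\end{equation}
By \eqref{eq: parameters} and \eqref{eq: dimension}, we have $m^2\lambda T\leq\eps N/4$ and $m^2\log2\leq\eps N/4$.
So the right-hand side of \eqref{eq: induction} is always at least $e^{-\eps N/2}\Vol(K)$.
Assume that \eqref{eq: induction} holds for $s-1$, and write $L:=L^{s-1}$.
The $j$-th slice of $L^s$ through $x$ is $(1-\lambda)L_j(x)+\lambda A_{ij}(x)$.
On the event from Lemma~\ref{l: flat}, its volume is at least $e^{-\lambda T}\Vol(L_j(x))$ by Theorem~\ref{th: BM}.
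That event does not depend on $x_j$ and has probability at least $1/2$.
Integrating over the remaining points, we get $\Vol(L^s)\geq\frac12e^{-\lambda T}\Vol(L)$, which proves the claim.

It remains to check that the last set $L^{m(m-1)}$ is contained in $D$.
Let $x$ be obtained from an element of $K$ by the whole sequence of moves.
Fix $(i,j)$, let $v_{ij}$ be the vector used in the $(i,j)$-move,
and let $x'$ and $x''$ be the configurations just before and just after this move.
The move changes only the $j$-th point, so \eqref{eq: A3} holds for $x''$ and $v_{ij}$.
Lemma~\ref{l: persist} with $u=\pm\delta v_{ij}$ then gives \eqref{eq: F}.

Next, fix a sign $\sigma$ and set $u:=-\lambda(x''_i+\sigma v_{ij})$, so that $u\in2\delta B$.
Since $x''_i=x'_i$ and $x''_j-\lambda v_{ij}=(1-\lambda)x'_j$, we have
$$\|x''_i+\sigma x''_j+u\|=(1-\lambda)\|x'_i+\sigma x'_j\|\leq1-\lambda+\eps.$$
By Lemma~\ref{l: persist}, $\|x_i+\sigma x_j+u\|\leq1-\lambda+2\eps$.
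Each move displaces a point by at most $3\lambda$, so $\|x_i-x''_i\|\leq3m\lambda$. Consequently,
$$\|(1-\lambda)x_i+\sigma(x_j-\lambda v_{ij})\|\leq\|x_i+\sigma x_j+u\|+\lambda\|x_i-x''_i\|\leq1-\lambda+3\eps,$$
which is \eqref{eq: G}.
\end{proof}

\section{The equilateral set}

The vectors $v_{ij}$ allow us to shorten any one edge of a configuration from $D$ with little effect on the others.
If the edge is almost of full length, the opposite displacement has to lengthen it, by the triangle inequality
(a reflection of this kind is also used in \cite{KM}).

\begin{proof}[Proof of Theorem~\ref{th: main}]
We keep the parameters \eqref{eq: parameters} and the assumption \eqref{eq: dimension},
and prove the statement for all $d_{ij}\in[1,1+3\eps]$.
By Proposition~\ref{p: large} and Lemma~\ref{l: tight}, there is $x\in D$ with
\begin{equation}\label{eq: almost}
1-2\eps\leq\|x_i-x_j\|\leq1\quad\mbox{for all }\;i\neq j.
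\end{equation}
Let $v_{ij}$ be the corresponding vectors.
For $t=(t_{ij})_{i<j}\in[-1,1]^{\binom m2}$, put $t_{ji}:=t_{ij}$ and define
$$p_i(t):=x_i+\frac\lambda4\sum_{j\neq i}t_{ij}v_{ij},\qquad i\leq m.$$

Fix $i<j$, and suppose first that $t_{ij}=1$. Then $p_i(t)-p_j(t)=\frac12(a+a')$, where
$$a:=x_i-x_j+\frac\lambda2(v_{ij}-v_{ji}),\qquad
a':=x_i-x_j+\frac\lambda2\sum_{k\neq i,j}(t_{ik}v_{ik}-t_{jk}v_{jk}).$$
By \eqref{eq: G}, applied to $(i,j)$ and to $(j,i)$, both vectors
$$(1-\lambda)x_i-x_j+\lambda v_{ij}\quad\mbox{and}\quad x_i-(1-\lambda)x_j-\lambda v_{ji}$$
have norm at most $1-\lambda+3\eps$. Their average is $a-\frac\lambda2(x_i-x_j)$, so \eqref{eq: almost} gives
$$\|a\|\leq1-\lambda/2+3\eps.$$
The absolute values of the coefficients of the vectors $v_{ik},v_{jk}$ in $a'$ add up to at most $(m-2)\lambda\leq\delta$.
Hence $a'$ is a convex combination of the vectors $x_i-x_j\pm\delta v_{ik}$ and $x_i-x_j\pm\delta v_{jk}$, $k\neq i,j$.
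By \eqref{eq: F}, applied to the pairs $(i,k)$ and $(j,k)$, we get $\|a'\|\leq1+3\eps$. Since $\lambda=40\eps$, we conclude that
$$\|p_i(t)-p_j(t)\|\leq1-\lambda/4+3\eps=1-7\eps\qquad\mbox{whenever }\;t_{ij}=1.$$

Now suppose that $t_{ij}=-1$. The average of $p_i(t)-p_j(t)$ and $p_i(-t)-p_j(-t)$ is $x_i-x_j$.
Applying the last estimate to $-t$ and using \eqref{eq: almost}, we obtain
$$\|p_i(t)-p_j(t)\|\geq2(1-2\eps)-(1-7\eps)=1+3\eps\qquad\mbox{whenever }\;t_{ij}=-1.$$
Thus the functions $f_{ij}(t):=\|p_i(t)-p_j(t)\|-d_{ij}$ satisfy the assumptions of Theorem~\ref{th: PM}.
At their common zero, the points $p_1(t),\dots,p_m(t)$ have the prescribed distances.
\end{proof}

Corollary~\ref{c: equilateral} follows by taking $m$ of order $(n/\log n)^{1/4}$.
For bounded $n$ it is enough to note that $e(X)\geq2$ and to adjust the constant.

\section{Remarks and open questions}

\begin{itemize}

\item The exponent $1/4$ comes from two competing requirements.
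Lemma~\ref{l: tight} needs $\eps$ to be at least of order $m\log m/n$.
Proposition~\ref{p: large} needs the cost $T$ of a flat direction, which is of order $\delta^2n/\eps$, to be below $n/m$.
With $\delta$ of order $m\eps$, this forces $\eps$ to be at most of order $m^{-3}$.
The choice $\delta=m\lambda$ is dictated by the triangle inequality used for the vector $a'$.
In the Euclidean space these terms are almost orthogonal, and $\sqrt m\,\lambda$ would suffice.
A substitute for this cancellation in arbitrary norms would raise the exponent to $1/3$.

\item The interval $[1,1+cm^{-3}]$ in Theorem~\ref{th: main} cannot be replaced with $[1,1+Cm^{-1}]$ for a large constant $C$,
whatever the dimension.
Indeed, split an even number $m$ of points in a Hilbert space into two halves,
with distances $1+s$ inside each half and distances $1$ between the halves.
Computing the distance between the two barycenters gives $(1+s)^2(1-2/m)\leq1$.
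It would be interesting to know whether an interval of length $c/m$ is admissible when $n$ is polynomial in $m$.

\item The main open question remains whether $e(X)\geq cn$ for all $n$-dimensional spaces.
In our model the errors in the distances are of order $m/n$, while the previous remark shows that
one cannot count on correcting arbitrary errors larger than $C/m$.
For this reason we expect that going beyond $\sqrt n$ will take a different random model,
or an argument that uses the randomness of the errors.

\end{itemize}

\end{document}
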